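\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}
\newcommand{\K}{\mathbb K}
\newcommand{\HH}{\mathcal H}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\gp}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inj}{inj}

\title{Group rings and logarithmic displacement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose a group acts on a $\delta$-hyperbolic space with minimal displacement at least $32\delta(\log_2n+7)$. We show that $n$-generated ideals in its group algebra are free, and that invertible $n\times n$ matrices are products of elementary and diagonal ones. Avramidi and Delzant proved this for displacement of order $n\log n$. For freeness, the order $\log n$ is optimal. We deduce Gromov's conjecture on free subgroups, and lower bounds for the rank and the Morse complexity of a closed hyperbolic manifold that are exponential in its injectivity radius.
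\end{abstract}

\maketitle

\section{Introduction}

Fix a field $\K$. Cohn discovered that linear algebra over the group algebra of a free group works much as it does over a euclidean ring: ideals are free modules \cite{cohnfir}, and $\mathrm{GL}_n$ coincides with the subgroup $\mathrm{GE}_n$ generated by elementary and diagonal matrices \cite{cohngl}. Hog-Angeloni \cite{hog} explained the first fact through the action of the group on a tree. One can then ask how much survives when the tree is replaced by a hyperbolic space $\HH$. The relevant quantity is the \emph{minimal displacement} of the action, the infimum of the distances $|gx-x|$ over $x\in\HH$ and $g\neq1$. After work on one and two generators in \cite{delzant} and \cite{avramidi}, Avramidi and Delzant obtained the following answer.

\begin{theorem}[Avramidi--Delzant {\cite[Theorem 4]{AD}}]\label{old}
If $G$ acts on a $\delta$-hyperbolic space with minimal displacement greater than $100\delta\log_2((n+1)!)$, then $n$-generated ideals in $\K[G]$ are free and $\mathrm{GL}_n(\K[G])=\mathrm{GE}_n(\K[G])$.
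\end{theorem}

This bound grows like $n\log n$. We show that the following hypothesis is enough.

\medskip
\noindent$(\mathcal L_n)$: \emph{For some $\delta>0$, the group $G$ acts on a $\delta$-hyperbolic space with minimal displacement at least $32\delta(\log_2n+7)$.}
\medskip

As in \cite{AD}, a $\delta$-hyperbolic space is a geodesic space with $\delta$-thin triangles, actions are isometric, and neither the space nor the action has to be proper. Ideals and modules are left ideals and left modules. A \emph{trivial unit} is an element $\lambda g$ with $\lambda\in\K^*$ and $g\in G$.

\begin{theorem}\label{main}
Let $G$ be a group satisfying $\mathcal L_n$.
\begin{enumerate}
\item[1.] Every $n$-generated submodule of a free $\K[G]$-module is free. In particular, $n$-generated ideals are free.
\item[2.] The group $\mathrm{GL}_n(\K[G])$ is generated by elementary matrices and diagonal matrices of trivial units. In particular, it equals $\mathrm{GE}_n(\K[G])$.
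\end{enumerate}
\end{theorem}

The hypothesis $\mathcal L_n$ is weaker than that of Theorem \ref{old} for all $n\geq2$. (For $n=1$, displacement greater than $4\delta$ suffices by \cite{delzant}.) Its order of growth cannot be lowered.

\begin{example}
The hyperbolic plane has $1$-thin triangles. Buser and Sarnak \cite{BS} constructed closed hyperbolic surfaces of arbitrarily large genus $\gamma$ with systole at least $\frac43\ln\gamma-O(1)$. The augmentation ideal of such a surface group has $n=2\gamma$ generators, and it is not free because the group has cohomological dimension two over $\K$. As $\frac43\ln2>0.9$, Theorem \ref{main}.1 fails for displacement $\delta(0.9\log_2n+C)$, whatever the constant $C$. Surfaces with logarithmic systole exist in every large genus; see \cite{cai}.
\end{example}

We do not determine the best coefficient of $\log_2n$, and we claim optimality of the order only for the first part of the theorem. Applying that part to augmentation ideals leads to a statement about subgroups.

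\begin{corollary}\label{subgroups}
If $G$ satisfies $\mathcal L_n$, then every $n$-generated subgroup of $G$ is free. If the action is also metrically proper, the orbit maps of such a subgroup are quasi-isometric embeddings.
\end{corollary}

That displacement of order $\log n$ should force freeness was stated by Gromov in \cite[5.3.A]{gromovhyp} and later posed by him as a conjecture in \cite[2.4]{gromovexp}. Corollary \ref{subgroups} proves the conjecture, including the explicit form recorded in \cite{AD}, with the bound $1000\delta\log_2(n+100)$. The existence of some bound depending on $n$ was proved by Arzhantseva \cite{arzhantseva} and Kapovich--Weidmann \cite{KW}. To our knowledge the best general bounds were of order $n\log n$ \cite{gromovexp,AD}. The logarithmic bound was known for certain towers of covers of hyperbolic $3$-manifolds, by Belolipetsky \cite{bel} and Belolipetsky--D\'oria \cite{BD}.

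\subsection*{Applications}
Avramidi and Delzant showed in \cite{AD,AD2} how freeness of ideals bounds the topological complexity of a manifold from below. Their bounds grow slightly less than linearly with the injectivity radius. With Theorem \ref{main} they become exponential.

\begin{theorem}\label{manifolds}
Let $M$ be a closed riemannian manifold of dimension $d\geq2$, curvature $\leq-1$ and injectivity radius $\inj(M)\geq112$. Put $N=2^{\inj(M)/16-7}$.
\begin{enumerate}
\item[1.] The group $\pi_1M$ needs more than $N$ generators.
\item[2.] For $0<k<d$, every Morse function on $M$ has more than $N$ critical points of index $k$.
\item[3.] For $0<k<d-m$, every PL map $M\to\mathbb R^m$ has a fiber on which every cell structure has more than $N$ cells of dimension $k$.
\end{enumerate}
\end{theorem}

In dimension three, part 2 is known with a better exponent from the Heegaard genus estimate of Bachman, Cooper and White \cite{BCW}. The algebraic consequences drawn in \cite{AD} improve in the same way.

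\begin{theorem}\label{further}
Let $G$ be a group satisfying $\mathcal L_n$.
\begin{enumerate}
\item[1.] If $\K$ is finite and $G$ is finitely generated, so is $\mathrm{GL}_n(\K[G])$.
\item[2.] An $n$-generated submodule of a free $\mathbb Z[G]$-module is free whenever the quotient is a torsion-free abelian group.
\item[3.] For $0<k<\mathrm{cd}(G)$, every $K(G,1)$ complex has more than $n$ cells of dimension $k$. In particular, if $G$ has a presentation with $n$ relators, then $\mathrm{cd}(G)\leq2$.
\end{enumerate}
\end{theorem}

\subsection*{Division and deformation}
The proof of Theorem \ref{old} is a euclidean algorithm that shortens one generator at a time. It is found by an induction on $n$, and each step of the induction costs a logarithm. We keep an important tool from that proof, the graph that records cancellation among the points farthest from an origin, but we do not try to shorten generators.

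Instead we work with a basis of the module \emph{over the field} $\K$. We cut the space into spherical layers of thickness proportional to $\log n$ and, in each layer, choose basis elements greedily, those of small radius first. This basis is not $G$-invariant. Call it sparse if at most $n$ of its elements are centered near any one point. Two implications then feed each other.
\begin{itemize}
\item If the basis is sparse, even in a weak sense, then long division by it is local: the basis elements occurring in $\xi$ have radius not much larger than that of $\xi$, and those of comparable radius are centered close to $\xi$.
\item If division is local and the displacement is large, the coefficients of nearby basis elements define independent $\K[G]$-linear forms. A module with $n$ generators has room for at most $n$ of these, so the basis is sparse.
\end{itemize}
To enter this circle we deform. Given a linear map $\pi:\K[G]^n\to\K[G]^m$, we measure $\xi$ by the support of $(\xi,\pi\xi)$, giving the first component a weight $t$. For large $t$ the standard $\K$-basis is sparse. The two implications let us lower $t$ one unit at a time, \emph{with no loss in the constants}. When $t$ is very negative, the elements of very negative radius lie in the kernel of $\pi$, and they yield a direct summand.

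\section{Hyperbolic preliminaries}\label{prelim}

We rescale so that $\delta=1$, and fix a $1$-hyperbolic space $\HH$ with an origin $o$. We also fix $n\geq1$ and the integers
\[
\ell=\lceil\log_2(3n+1)\rceil,\qquad D=\ell+3\geq5.
\]

\subsubsection*{Gromov products}
Write $|x|=|x-o|$ and $\gp xy=\frac12(|x|+|y|-|x-y|)$. Thinness means that two sides $[z,x]$ and $[z,y]$ of a geodesic triangle, parametrized by arc length, stay within distance $1$ up to time $\frac12(|z-x|+|z-y|-|x-y|)$. It implies $\gp xz\geq\min(\gp xy,\gp yz)-1$. By bisection one gets Gromov's inequality (see \cite{gromovhyp,CDP})
\begin{equation}\label{gromov}
\gp{x_0}{x_k}\geq\min_{1\leq i\leq k}\gp{x_{i-1}}{x_i}-\lceil\log_2k\rceil.
\end{equation}

\subsubsection*{Weighted points}
Let $P$ be a set in which each element $p$ has a position $\bar p\in\HH$ and a weight $w(p)\in\mathbb R$. Weights may be negative, but we assume they are bounded below. Put
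\[
h(p)=|\bar p|+w(p),\qquad d(p,q)=|\bar p-\bar q|+w(p)+w(q),
\]
so that $d(p,p)=2w(p)$. The product $\gp pq:=\gp{\bar p}{\bar q}$ does not depend on the weights, and it equals $\frac12(h(p)+h(q)-d(p,q))$.

Let $\K[P]$ be the vector space with basis $P$. The \emph{height} and \emph{radius} of a non-zero $\xi\in\K[P]$ are
\[
h(\xi)=\max_{p\in\supp\xi}h(p),\qquad r(\xi)=\tfrac12\max_{p,q\in\supp\xi}d(p,q).
\]
We set $h(0)=r(0)=-\infty$. For each $\xi\neq0$ we choose a \emph{top point} $p_\xi\in\supp\xi$ of height $h(\xi)$, and define
\[
a(\xi)=h(\xi)-r(\xi),\qquad \beta(\xi)=\lfloor h(\xi)/2-r(\xi)\rfloor.
\]
These numbers are related by
\begin{equation}\label{abeta}
\beta(\xi)+h(\xi)/2\leq a(\xi)<\beta(\xi)+1+h(\xi)/2.
\end{equation}
In a tree with zero weights, $a(\xi)$ is the distance from $o$ to the center of the support. Among elements of about the same height, large $\beta$ means small radius.

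\subsubsection*{Shadows}
For $z\in P$ and $b\in\mathbb Z$ let
\[
U(z,b)=\{q\in P\mid \gp zq\geq b+h(q)/2\}.
\]

\begin{lemma}\label{shadow}
Let $\xi\neq0$. Then $\supp\xi\subset U(p_\xi,\beta(\xi))$. Conversely, if $\supp\xi\subset U(z,b)$, then $\beta(\xi)\geq b-1$.
\end{lemma}

\begin{proof}
The first claim follows from $d(p_\xi,q)\leq2r(\xi)$. For the second, take $q,q'\in\supp\xi$ with $d(q,q')=2r(\xi)$ and $h(q)\leq h(q')$. By \eqref{gromov}, $\gp q{q'}\geq b+h(q)/2-1$. Hence
\[
r(\xi)=\tfrac12(h(q)+h(q'))-\gp q{q'}\leq h(\xi)/2-b+1.\qedhere
\]
\end{proof}

\subsubsection*{Centers}
Let $q_1,q_2\in\supp\xi$ satisfy $d(q_1,q_2)=2r(\xi)$. The two numbers $r(\xi)-w(q_i)$ are non-negative and add up to $|\bar q_1-\bar q_2|$. So a geodesic $[\bar q_1,\bar q_2]$ contains a point $c$ with $|c-\bar q_i|=r(\xi)-w(q_i)$ for $i=1,2$. Any point obtained in this way is a \emph{center} of $\xi$. The next lemma is a weighted version of estimates in \cite[Sections 2 and 3]{AD}.

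\begin{lemma}\label{centers}
Let $c,c'$ be centers of $\xi,\xi'$. If $\gp{p_\xi}{p_{\xi'}}\geq T$ and $a(\xi),a(\xi')\geq T+1$, then
\[
|c-c'|\leq a(\xi)+a(\xi')-2T+6.
\]
\end{lemma}

\begin{proof}
For any $x\in\HH$, thinness of the triangle $x,\bar q_1,\bar q_2$ gives an index $i$ with $|x-c|+|c-\bar q_i|\leq|x-\bar q_i|+1$, that is,
\[
|x-c|+r(\xi)\leq|x-\bar q_i|+w(q_i)+1.
\]
Taking $x=o$ gives $|c|\leq a(\xi)+1$. Taking $x=\bar p$ with $p=p_\xi$ gives $|\bar p-c|+w(p)\leq r(\xi)+1$, and therefore
\[
\gp c{\bar p}\geq|\bar p|-|\bar p-c|\geq a(\xi)-1\geq T.
\]
The same holds for $\xi'$. Now \eqref{gromov} gives $\gp c{c'}\geq T-2$, and we conclude from $|c-c'|=|c|+|c'|-2\gp c{c'}$.
\end{proof}

\section{Extremal graphs and greedy bases}\label{graphs}

No group appears in this section. We fix a vector subspace $F\subset\K[P]$.

\subsection{The graph $\Gamma_H(\E)$}
Let $\E\subset F$ be a finite set of elements of height greater than $H$. Following \cite[Section 3]{AD}, we form the graph $\Gamma_H(\E)$ with vertex set $\E$, in which two elements are adjacent if their supports share a point of height greater than $H$. Different components cannot cancel above height $H$. More precisely:

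\medskip
\noindent$(*)$ \emph{Let $\xi=\eta+\sum_{e\in\E}\mu_ee$ with $h(\eta)\leq H$, and let $\xi_C=\sum_{e\in C}\mu_ee$ for a component $C$. Then every point of $\supp\xi_C$ of height greater than $H$ lies in $\supp\xi$.}
\medskip

An \emph{$H$-crowd} is a set of $n+1$ distinct elements $e_0,\dots,e_n$ of height greater than $H$ such that, for some integer $b$ and all $i,j$,
\begin{equation}\label{crowd}
b\leq\beta(e_i)<b+\ell,\qquad \gp{p_{e_i}}{p_{e_j}}\geq b+H/2-\ell.
\end{equation}
In the absence of crowds, the loss in Gromov's inequality along a path of the graph is at most $\ell$, however long the path is. This takes the place of the bound $2^n-2$ on path lengths in \cite[Proposition 21]{AD}.

\begin{lemma}\label{chain}
Suppose that $\Gamma_H(\E)$ is connected, that $\E$ contains no $H$-crowd, and that $\beta\geq b$ on $\E$. If $q,q'$ are points of height greater than $H$ in the supports of members of $\E$, then
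\[
\gp q{q'}\geq b+H/2-\ell.
\]
\end{lemma}

\begin{proof}
We use induction on the cardinality of $\E$, and may assume that $b=\min_\E\beta$. Choose distinct $e_1,\dots,e_k\in\E$ and points $q=q_0,q_1,\dots,q_k=q'$ of height greater than $H$, with $k\geq1$ and $q_{i-1},q_i\in\supp e_i$. Call $e_i$ large if $\beta(e_i)<b+\ell$, and small otherwise.

We build a new sequence of points from $q$ to $q'$. A large $e_i$ is crossed in two steps, $q_{i-1},p_{e_i},q_i$. Both have Gromov product at least $b+H/2$, by Lemma \ref{shadow}. A maximal run $e_i,\dots,e_j$ of small elements is crossed in the single step $q_{i-1},q_j$. The run is a connected proper subset of $\E$ on which $\beta\geq b+\ell$. So by induction this step also has product at least $b+H/2$.

Suppose that more than $n$ of the $e_i$ are large. The top points of any two of the first $n+1$ are at most $3n\leq2^\ell$ steps apart, so by \eqref{gromov} these elements form an $H$-crowd. This is excluded. Thus at most $n$ are large, the sequence has at most $2n+(n+1)\leq2^\ell$ steps, and \eqref{gromov} gives the result.
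\end{proof}

\subsection{Greedy bases}
Given a $\K$-basis $\B$ of $F$, the \emph{terms} of $\xi\in F$ are the members of $\B$ that have non-zero coefficient in its expansion. The intervals $(H,H+4D]$ with $H\in4D\mathbb Z$ are called \emph{layers}, and $\B_H$ denotes the set of $e\in\B$ with $h(e)\in(H,H+4D]$. We call $\B$ \emph{greedy} if, whenever $h(\xi)$ lies in the layer $(H,H+4D]$,
\begin{itemize}
\item every term of $\xi$ has height at most $H+4D$, and
\item every term $e\in\B_H$ of $\xi$ has $\beta(e)\geq\beta(\xi)$.
\end{itemize}
The first condition implies that a non-trivial combination of members of $\B_H$ has height greater than $H$.

Greedy bases exist, by the usual greedy construction \cite{edmonds}. Indeed, let $V$ be the quotient of $\{\xi\in F\mid h(\xi)\leq H+4D\}$ by $\{\xi\in F\mid h(\xi)\leq H\}$, and let $V_b\subset V$ be spanned by the classes of elements with $\beta\geq b$. Since weights are bounded below, $V_b=0$ for large $b$. As $b$ decreases, extend a basis of $V_{b+1}$ to a basis of $V_b$ by classes of elements with $\beta=b$, and let $\B_H$ consist of all the elements used. Heights are bounded below, so the union of the $\B_H$ is a basis of $F$. It is greedy by construction.

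We use two notions of thinness for a greedy basis. It is \emph{uncrowded} if no $\B_H$ contains an $H$-crowd. It is \emph{sparse} if one can choose a center $c_e$ for each $e\in\B$ so that no $n+1$ distinct members have centers pairwise within distance $22D$.

\begin{lemma}\label{sparse}
A sparse basis contains no $H$-crowd of elements of height at most $H+8D$. In particular, it is uncrowded.
\end{lemma}

\begin{proof}
For a crowd as in \eqref{crowd}, put $T=b+H/2-\ell$. By \eqref{abeta}, $T+1\leq a(e_i)<T+2\ell+4D$. By Lemma \ref{centers}, the centers are pairwise within $4\ell+8D+6<22D$.
\end{proof}

\subsection{Division}
Expanding an element in a greedy basis is a long division that clears one layer at a time. Each layer costs at most $D$ in the value of $\beta$.

\begin{lemma}\label{division}
Let $\B$ be an uncrowded greedy basis. Let $H_0\in4D\mathbb Z$ and $H_j=H_0-4Dj$. Suppose that $\xi\in F$ has $h(\xi)\leq H_0$ and $\supp\xi\subset U(z,b)$. Then each term $e$ of $\xi$ with $H_{j+1}<h(e)\leq H_j$ satisfies
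\[
\beta(e)\geq b-jD-1,\qquad \gp z{p_e}\geq b-(j+1)D+1+H_{j+1}/2.
\]
\end{lemma}

\begin{proof}
Let $\xi_j$ be the part of the expansion of $\xi$ formed by the terms of height at most $H_j$, so that $\xi_0=\xi$. Put $b_j=b-jD$. Assuming that $\supp\xi_j\subset U(z,b_j)$, we prove the two inequalities for $j$ and the inclusion $\supp\xi_{j+1}\subset U(z,b_{j+1})$.

Write $H=H_{j+1}$, and let $\E$ be the set of terms of $\xi$ in $\B_H$. If $\E$ is empty, there is nothing to prove. Otherwise $h(\xi_j)$ lies in $(H,H+4D]$, and greediness and Lemma \ref{shadow} give $\beta(e)\geq\beta(\xi_j)\geq b_j-1$ for all $e\in\E$.

Let $C$ be the component of $e$ in $\Gamma_H(\E)$. The part of the expansion indexed by $C$ has a point $q_0$ of height greater than $H$ in its support. By $(*)$, $q_0\in\supp\xi_j$, so $\gp z{q_0}\geq b_j+H/2$. Lemma \ref{chain} gives $\gp{q_0}{p_e}\geq b_j-1+H/2-\ell$. Hence
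\[
\gp z{p_e}\geq b_j-\ell-2+H/2=b_{j+1}+1+H/2.
\]

Finally, let $q\in\supp\xi_{j+1}$, so that $h(q)\leq H$. If $q\in\supp\xi_j$, then $q\in U(z,b_j)\subset U(z,b_{j+1})$. If not, $q\in\supp e$ for some $e\in\E$, and $\gp{p_e}q\geq b_j-1+h(q)/2$. Combining this with the last display gives $\gp zq\geq b_{j+1}+h(q)/2$.
\end{proof}

Descending one layer lowers $h/2$ by $2D$, which is more than the loss in $\beta$. So radii shrink as the division proceeds, and this makes it local.

\begin{proposition}\label{local}
Let $\B$ be an uncrowded greedy basis, and let $e$ be a term of $\xi$. Then, for any centers $c_\xi$ and $c_e$,
\begin{align}
r(e)&<r(\xi)+2D+2,\label{radius}\\
|c_\xi-c_e|&<3\,(r(\xi)-r(e))+10D+10.\label{location}
\end{align}
\end{proposition}

\begin{proof}
Apply Lemma \ref{division} with $z=p_\xi$, $b=\beta(\xi)$, and $H_1<h(\xi)\leq H_0$. Let $j\geq0$ be such that $H_{j+1}<h(e)\leq H_j$. We have
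\[
r(e)\leq H_j/2-(b-jD-1),\qquad r(\xi)>H_1/2-b-1.
\]
Subtracting gives
\begin{equation}\label{depth}
jD<r(\xi)-r(e)+2D+2,
\end{equation}
which implies \eqref{radius}.

Put $T=b-(j+1)D+1+H_{j+1}/2$, so that $\gp{p_\xi}{p_e}\geq T$. By \eqref{abeta}, both $a(\xi)$ and $a(e)$ are at least $b-jD-1+H_{j+1}/2\geq T+1$. Lemma \ref{centers} gives
\begin{align*}
|c_\xi-c_e|&\leq(h(\xi)-2b)+(h(e)-H_{j+1})-r(\xi)-r(e)+2(j+1)D+4\\
&<r(\xi)-r(e)+2jD+6D+6,
\end{align*}
since $h(\xi)-2b<2r(\xi)+2$ and $h(e)-H_{j+1}\leq4D$. Inserting \eqref{depth} yields \eqref{location}.
\end{proof}

\subsection{Changing the weights}

\begin{proposition}\label{change}
Let $w,w'$ be weights on $P$ with $w-1\leq w'\leq w$. If $F$ has a sparse greedy basis for $w$, then every greedy basis for $w'$ is uncrowded.
\end{proposition}

\begin{proof}
Primes indicate quantities computed with $w'$. Let $\B$ be a sparse greedy basis for $w$, and let $\B'$ be greedy for $w'$. Suppose that $\xi_0,\dots,\xi_n\in\B'_H$ form an $H$-crowd, with top points $z_0,\dots,z_n$ for $w'$. Thus
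\[
b\leq\beta'(\xi_i)<b+\ell,\qquad\gp{z_i}{z_j}\geq b+H/2-\ell.
\]
We will break a non-trivial combination of the $\xi_i$ into pieces too small to have any $\xi_i$ as a term.

\smallskip
\emph{There are few large terms.} We have $h(\xi_i)\leq H+8D$ and $\supp\xi_i\subset U'(z_i,b)\subset U(z_i,b-1)$. The basis $\B$ is uncrowded, so Lemma \ref{division} applies, with $H_0=H+8D$ and $j\in\{0,1\}$. It shows that each $\B$-term $e$ of $\xi_i$ with $h(e)>H$ satisfies
\[
\beta(e)\geq b-D-2,\qquad\gp{z_i}{p_e}\geq b-2D+H/2.
\]
Call such a term large if $\beta(e)<b+4D$, and put $T=b-2D-2+H/2$. By \eqref{gromov}, the top points of any two large terms, of the same or of different $\xi_i$, have product at least $T$. By \eqref{abeta}, a large term has $T+1\leq a(e)<T+10D+2$. By Lemma \ref{centers}, the centers of the large terms are pairwise within $20D+10\leq22D$. Since $\B$ is sparse, there are at most $n$ large terms in all.

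\smallskip
\emph{Eliminating them.} It follows that there is a non-trivial $\K$-linear combination $\xi$ of $\xi_0,\dots,\xi_n$ in which every large term has coefficient zero. Let $\E$ be the set of $\B$-terms of $\xi$ with $h>H$. Then $\beta\geq b+4D$ on $\E$, and $\E$ contains no $H$-crowd by Lemma \ref{sparse}. Grouping the expansion by the components of $\Gamma_H(\E)$, we write
\[
\xi=\eta+\sum_C\xi_C,\qquad h'(\eta)\leq h(\eta)\leq H.
\]
By $(*)$, a point of $\supp\xi_C$ either has $h\leq H$ or belongs to $\supp\xi$. Hence $h'(\xi_C)\leq H+4D$.

Fix $C$, and let $z$ be the top point of one of its members. Given $q\in\supp\xi_C$, choose $e\in C$ with $q\in\supp e$. Lemmas \ref{chain} and \ref{shadow} give
\begin{align*}
\gp z{p_e}&\geq b+4D+H/2-\ell\geq b+2D-\ell+h'(q)/2,\\
\gp{p_e}q&\geq b+4D+h'(q)/2.
\end{align*}
So $\supp\xi_C\subset U'(z,b+2D-\ell-1)$, and by Lemma \ref{shadow}
\[
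\beta'(\xi_C)\geq b+2D-\ell-2>b+\ell.
\]
Since $\B'$ is greedy, no $\xi_i$ is a $\B'$-term of $\eta$ or of any $\xi_C$. But some $\xi_i$ is a $\B'$-term of their sum $\xi$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Let $G$ satisfy $\mathcal L_n$ with $\delta=1$. Since $\ell\leq\log_2(6n)$, we have $32D+44=32\ell+140<32\log_2n+223$. Thus
\begin{equation}\label{displacement}
|gx-x|>32D+44\qquad\text{for all }x\in\HH\text{ and }g\neq1.
\end{equation}
Put $R=\K[G]$ and $F=R^n$, with standard basis $v_1,\dots,v_n$. Tensoring with the trivial module $\K$ shows that $R^k$ does not surject onto $R^{k+1}$, so free modules have a well-defined rank.

We argue by induction on $n$. As $\mathcal L_n$ implies $\mathcal L_k$ for $k<n$, \emph{we assume throughout this section that both parts of Theorem \ref{main} hold with $n-1$ in place of $n$}. For $n=1$ this assumption is empty. It enters only through the two algebraic lemmas below, and has no effect on the constants.

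\subsection{Free factors and elementary vectors}
A \emph{free factor} of $F$ is a submodule spanned by part of an $R$-basis.

\begin{lemma}\label{kernels}
Let $Q\neq F$ be a free factor. The common kernel of any family of $R$-linear maps $Q\to R$ is a free factor of $F$.
\end{lemma}

\begin{proof}
We may assume that one of the maps is non-zero. Its image has $n-1$ generators, so it is free, and the map onto it splits. Its kernel is then a quotient of $Q$, so it too has $n-1$ generators and is free. Thus the kernel is a free factor of smaller rank. Restrict the other maps to it and use induction on the rank.
\end{proof}

An $R$-basis of $F$ is \emph{elementary} if it can be reached from the standard one by repeatedly adding a multiple of one member to another, or multiplying a member by a trivial unit. Permutations are compositions of such moves. Theorem \ref{main}.2 says that every basis is elementary.

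A vector is \emph{elementary} if it belongs to an elementary basis. Every basis containing an elementary vector $u$ is elementary. Indeed, by induction any two bases of $F/Ru\cong R^{n-1}$ are related by moves. These moves lift to $F$, after which the two bases differ only by multiples of $u$.

By a \emph{monomial} we mean zero or a trivial unit.

\begin{lemma}\label{exchange}
Let $\Lambda,\Lambda':F\to R$ be $R$-linear, with $\Lambda(u)=\Lambda'(u')=1$. Suppose that $\Lambda(u')$ or $\Lambda'(u)$ is a monomial. If $u$ is elementary, then so is $u'$.
\end{lemma}

\begin{proof}
Take an elementary basis $u,u_2,\dots,u_n$. After subtracting multiples of $u$, we may assume that $u_2,\dots,u_n$ is a basis of $Q=\ker\Lambda$. There are four cases.

If $\Lambda(u')$ is a trivial unit, then $u',u_2,\dots,u_n$ is an elementary basis.

If $\Lambda'(u)$ is a trivial unit, apply the first case with the form $\xi\mapsto\Lambda'(\xi)\Lambda'(u)^{-1}$ in place of $\Lambda$.

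If $\Lambda(u')=0$, then $Q=Ru'\oplus(Q\cap\ker\Lambda')$. The second summand has $n-1$ generators, so it is free. Hence $u$ and $u'$ are distinct members of a basis of $F$, and this basis is elementary because it contains $u$.

If $\Lambda'(u)=0$, the third case applies to $u''=u'-\Lambda(u')u$. So $u$ and $u''$ are distinct members of an elementary basis, and one move replaces $u''$ by $u'$.
\end{proof}

\subsection{The deformation}
Fix an $R$-linear map $\pi:F\to R^m$. We identify $F$ with its graph in $R^n\oplus R^m=\K[P]$, where $P=G\times\{1,\dots,n+m\}$. The point $(g,i)$ is given the position $go$. For an integer $t$, let $w_t$ be the weight equal to $t$ on the \emph{source points}, those with $i\leq n$, and equal to $0$ on the remaining \emph{target points}.

The corresponding radius $r_t$ is $G$-invariant, and if $c$ is a center of $\xi$, then $gc$ is a center of $g\xi$. Therefore the $\K$-span $F^t_s$ of $\{\xi\in F\mid r_t(\xi)\leq s\}$ is an $R$-submodule. From $r_t-1\leq r_{t-1}\leq r_t$ we get
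\begin{equation}\label{interleave}
F^t_s\subset F^{t-1}_s\subset F^t_{s+1}.
\end{equation}

A vector $u\in F$ is a \emph{$t$-marker} if there is an $R$-linear $\Lambda:F\to R$ such that $\Lambda(u)=1$, and $\Lambda(\xi)$ is a monomial whenever $r_t(\xi)\leq r_t(u)+1$. Markers carry elementary bases along the deformation.

\begin{lemma}\label{markers}
If some $t$-marker is elementary, then all $t$-markers and all $(t-1)$-markers are elementary.
\end{lemma}

\begin{proof}
Let $u$ be an elementary $t$-marker and $u'$ a $t'$-marker, where $t'\in\{t,t-1\}$. Either $r_t(u')\leq r_t(u)+1$, or else $r_{t'}(u)\leq r_t(u)<r_t(u')-1\leq r_{t'}(u')$. In both cases Lemma \ref{exchange} applies.
\end{proof}

\begin{theorem}\label{deformation}
The following hold for every integer $t$.
\begin{enumerate}
\item[(A)] $F$ has a sparse greedy basis for $w_t$.
\item[(B)] For each $s\in\mathbb R$ there is a free factor $E^t_s$ with $F^t_s\subset E^t_s\subset F^t_{s+2D+2}$.
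\item[(C)] There is an elementary $t$-marker.
\end{enumerate}
\end{theorem}

\begin{proof}
We use descending induction on $t$.

\smallskip
\emph{Large $t$.} Let $t\geq0$ exceed $|go|$ for each of the finitely many $g$ occurring in $\pi(v_1),\dots,\pi(v_n)$. Every target point in the support of an element $\xi$ is then positioned within distance $t$ of a source point of that support. So $h(\xi)$ and $r_t(\xi)$ can be computed from source points alone. In particular, $gv_i$ has height $|go|+t$, radius $t$, and center $go$.

Consider the $\K$-basis $\{gv_i\}$. If $e$ is a term of $\xi$, then $h(e)\leq h(\xi)$, and the triangle inequality gives $2r_t(\xi)\geq h(\xi)-h(e)+2t$. So $\beta(e)\geq\beta(\xi)$, and the basis is greedy. Among any $n+1$ of its members, two have the same index $i$, so it is sparse by \eqref{displacement}. This proves (A). The module $F^t_s$ is $0$ for $s<t$ and $F$ for $s\geq t$, which gives (B). If $r_t(\xi)\leq t+1$, then by \eqref{displacement} all source points of $\xi$ involve the same group element. So the first coordinate form shows that $v_1$ is a $t$-marker, which gives (C).

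\smallskip
Now assume the three statements for $t$. Let $\B$ be any greedy basis for $w_{t-1}$, and choose centers $c_e$. By (A) and Proposition \ref{change}, $\B$ is uncrowded, so Proposition \ref{local} applies to it. We abbreviate $r=r_{t-1}$ and $F_s=F^{t-1}_s$. By (B) and \eqref{interleave}, the free factors $N_s=E^t_{s+1}$ satisfy
\begin{equation}\label{sandwich}
F_s\subset N_s\subset F_{s+2D+3}.
\end{equation}

\smallskip
\emph{Linear forms, and proof of} (C). For $e\in\B$, let $\lambda_e:F\to\K$ be the coefficient of $e$, and consider the expression
\begin{equation}\label{series}
\sum_{g\in G}\lambda_e(g^{-1}\xi)\,g.
\end{equation}
Suppose that $\xi\neq0$ has center $c$ and $r(\xi)\leq r(e)+2D+4$. If $\lambda_e(g^{-1}\xi)\neq0$, then $|g^{-1}c-c_e|<16D+22$ by \eqref{location}. By \eqref{displacement} this happens for at most one $g$. So \eqref{series} is a monomial for such $\xi$, and it equals $1$ for $\xi=e$.

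Consequently \eqref{series} is a finite sum on $F_{r(e)+2D+4}$, and defines an $R$-linear map from this module to $R$. By \eqref{sandwich}, we can restrict this map to $N_{r(e)+1}$. Composing with a projection of $F$ onto that free factor, we obtain an $R$-linear map
\[
\Lambda_e:F\to R\quad\text{that is given by \eqref{series} on }F_{r(e)+1}.
\]
Thus every $e\in\B$ is a $(t-1)$-marker. By Lemma \ref{markers} it is elementary, which proves (C) for $t-1$. It also follows that $\ker\Lambda_e\cong F/Re$ is a free factor of rank $n-1$.

\smallskip
\emph{Proof of} (A). Suppose that distinct $e_0,\dots,e_n\in\B$ have centers $c_0,\dots,c_n$ pairwise within $22D$. Number them so that $r(e_0)\leq\dots\leq r(e_n)$, and let $j<i$. If $\lambda_{e_i}(g^{-1}e_j)\neq0$, then \eqref{location} gives $|g^{-1}c_j-c_i|<10D+10$, and so $|g^{-1}c_j-c_j|<32D+10$. This forces $g=1$, whereas $\lambda_{e_i}(e_j)=0$. We conclude that $\Lambda_{e_i}(e_j)=0$ for $j<i$. Since $\Lambda_{e_i}(e_i)=1$, the map
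\[
(\Lambda_{e_0},\dots,\Lambda_{e_n}):R^n\to R^{n+1}
\]
is onto, which is impossible. So $\B$ is sparse.

\smallskip
\emph{Proof of} (B). We have to recover the unit lost in \eqref{sandwich}. Fix $s$, let $\mathcal A$ be the set of $e\in\B$ with $r(e)>s+2D+2$, and define
\[
E=N_s\cap\bigcap_{e\in\mathcal A}\ker\Lambda_e.
\]
This is a free factor. That is clear if $\mathcal A$ is empty. Otherwise apply Lemma \ref{kernels}, taking $Q=N_s$ if $N_s\neq F$, and $Q=\ker\Lambda_e$ for one $e\in\mathcal A$ if $N_s=F$.

For $e\in\mathcal A$ we have $N_s\subset F_{r(e)+1}$, so $\Lambda_e$ is given by \eqref{series} on $N_s$. By \eqref{radius}, no element of radius at most $s$ has a term in $\mathcal A$. Hence $F_s\subset E$. On the other hand, if $\xi\in E$, the coefficient of $1\in G$ in \eqref{series} shows that $\lambda_e(\xi)=0$ for all $e\in\mathcal A$. So all terms of $\xi$ have radius at most $s+2D+2$, and $E\subset F_{s+2D+2}$. We may therefore take $E^{t-1}_s=E$.
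\end{proof}

\subsection{End of the proof}

\subsubsection*{Freeness}
An $n$-generated submodule of a free module is the image of some $\pi:F\to R^m$. If $\pi$ is injective, the image is free. Otherwise pick $\alpha\neq0$ in the kernel. Its support consists of source points, so $s=r_t(\alpha)$ tends to $-\infty$ with $t$. Choose $t$ so that $s+2D+2<0$. An element with a target point in its support has non-negative radius. So Theorem \ref{deformation}(B) gives
\[
\alpha\in E^t_s\subset F^t_{s+2D+2}\subset\ker\pi.
\]
Thus $\pi$ kills a non-zero free factor. Its image has $n-1$ generators, and is free by induction.

\subsubsection*{The group $\mathrm{GL}_n$}
Let $u_1,\dots,u_n$ be any basis of $F$, and let $\pi:F\to R^n$ send a vector to its coordinates in this basis. Choose $t<0$ so that $-t$ exceeds $|go|$ for every $g$ occurring in $u_1,\dots,u_n$. Every source point in the support of an element $\xi$ is positioned within distance $-t$ of a target point of that support. So $r_t(\xi)$ can be computed from target points alone. Hence $r_t(u_1)=0$, and if $r_t(\xi)\leq1$, then all coordinates of $\pi(\xi)$ are monomials. The first coordinate of $\pi$ therefore makes $u_1$ a $t$-marker. By Theorem \ref{deformation}(C) and Lemma \ref{markers}, $u_1$ is elementary, and so is the basis $u_1,\dots,u_n$. This completes the induction on $n$ and the proof of Theorem \ref{main}.\qed

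\section{Applications}

\subsection{Free subgroups}
The passage from free ideals to free subgroups is the one used in \cite[Corollary 34]{AD}. It rests on Dunwoody's extension of Stallings' theorem: a group of cohomological dimension at most one over $\K$ acts on a tree with finite vertex stabilizers \cite{dunwoody}.

\begin{proof}[Proof of Corollary \ref{subgroups}]
Subgroups inherit $\mathcal L_n$, so we may assume that $G$ is generated by $g_1,\dots,g_n$. The augmentation ideal of a non-trivial finite cyclic group $C$ has dimension $|C|-1$, so it is not free over $\K[C]$. By Theorem \ref{main}, $G$ is therefore torsion-free. Its augmentation ideal is generated by the $g_i-1$, so it is free. By Dunwoody's theorem $G$ acts freely on a tree, and is a free group.

Now suppose that the action is metrically proper, and normalize $\delta=1$. Apply Theorem \ref{deformation} to the map $\pi:F\to R$ with $\pi(v_i)=g_i-1$. Each member of a sparse greedy basis for $w_t$ is a term of some $gv_i$, and $r_t(gv_i)\leq r_0(v_i)$ for $t\leq0$. By \eqref{radius}, the radii of these basis elements are bounded by an integer $L$ independent of $t\leq0$.

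Let $g\neq1$, and let $(H,H+4D]$ be the layer containing $|go|$, so that $H\geq0$. Choose $\xi$ with $\pi(\xi)=g-1$. Then choose $t\leq0$ so negative that the source points of $\xi$ have negative height. The only point of $\supp\xi$ of height greater than $H$ is $z=(g,n+1)$. Expand $\xi$ in a sparse greedy basis $\B$. Let $\E$ be the set of its terms in $\B_H$, and $\eta$ the corresponding part of the expansion. By $(*)$, every component of $\Gamma_H(\E)$ has a member with $z$ in its support, so this graph is connected. Also $\beta\geq H/2-L$ on $\E$.

The support of $\eta$ contains $z$ and no other point of height greater than $H$. Since $\pi(\eta)$ has augmentation zero, it also contains a point $q=(g',n+1)$ with $h(q)=|g'o|\leq H$. Pick $e\in\E$ with $q\in\supp e$. Lemmas \ref{chain} and \ref{shadow} give
\[
\gp z{p_e}\geq H-L-\ell,\qquad\gp{p_e}q\geq(H+h(q))/2-L.
\]
Hence $\gp zq\geq(H+h(q))/2-L-\ell-1$, and so
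\[
|go-g'o|\leq L':=4D+2L+2\ell+2.
\]
We have moved to a lower layer by a step of bounded length. Repeating this, we write $g$ as a product of at most $|go|/(4D)+1$ elements that move $o$ by at most $L'$. By properness there are finitely many such elements. So word length is bounded by an affine function of $|go|$, and the orbit map is a quasi-isometric embedding.
\end{proof}

\subsection{Cell decompositions and Morse theory}
The remaining deductions are due to Avramidi and Delzant \cite{AD,AD2}. We recall them, with Theorem \ref{main} as the new input.

\begin{proposition}\label{cells}
Let $G$ satisfy $\mathcal L_n$, and let $f:Y\to BG$ be a map from a connected cell complex that is non-zero on $H_d(-;\K)$. Then $Y$ has more than $n$ cells of each dimension $0<k<d$.
\end{proposition}

\begin{proof}
Let $C_*$ be the cellular chain complex, over $\K$, of the $G$-cover of $Y$ induced by $f$. If $Y$ has at most $n$ cells of dimension $k$, then $\partial C_k$ is free by Theorem \ref{main}. So $C_*$ maps onto the complex of free modules
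\[
0\to\partial C_k\to C_{k-1}\to\dots\to C_0.
\]
The latter has an augmentation-preserving chain map to the resolution $C_*(EG;\K)$. The composite $C_*\to C_*(EG;\K)$ vanishes in degree $d$. Any two augmentation-preserving chain maps from a free complex to a resolution are homotopic, so $f$ is zero on $H_d(-;\K)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{manifolds}]
The universal cover of $M$ is $\mathrm{CAT}(-1)$, so it has $1$-thin triangles. The group $G=\pi_1M$ acts on it with minimal displacement $2\inj(M)$. Thus $G$ satisfies $\mathcal L_n$ for $n=\lfloor N\rfloor\geq1$. We have $M=BG$ and $H_d(M;\mathbb F_2)\neq0$. So $G$ is not free, and part 1 follows from Corollary \ref{subgroups}. A Morse function gives a complex homotopy equivalent to $M$ with one $k$-cell for each critical point of index $k$, so part 2 follows from Proposition \ref{cells}.

For part 3 we use \cite[Theorem 2]{AD2}. It states that if $n$-generated ideals in $\K[G]$ are free, $k>0$, and every fiber of a PL map $Y\to Z$ has a cell structure with at most $n$ cells of dimension $k$, then the chain map induced by any $Y\to BG$ is homotopic to one that vanishes above degree $k+\dim Z$. For the identity of $M$ and $\K=\mathbb F_2$, this is impossible when $k+m<d$.
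\end{proof}

\subsection{Finite generation and integral coefficients}

\begin{proof}[Proof of Theorem \ref{further}]
1. The diagonal matrices of trivial units form the finitely generated group $(\K^*\times G)^n$. Every elementary matrix is a product of conjugates, under this group, of elementary matrices whose off-diagonal entry is $1$. Now use Theorem \ref{main}.2.

2. We use the form of Bass's local-to-global argument \cite{bass} given in \cite[Proposition 38]{AD}. Let $S$ be a ring such that, over $S\otimes\mathbb Q$ and over each $S\otimes\mathbb F_p$, the $n$-generated submodules of free modules are free of unique rank. Assume also that $\mathrm{GL}_k(S\otimes\mathbb F_p)=\mathrm{GE}_k(S\otimes\mathbb F_p)$ for all $k<n$ and all primes $p$. The proposition says that an $n$-generated submodule of a free $S$-module is free if both it and the quotient are torsion-free abelian groups. For $S=\mathbb Z[G]$, the hypotheses hold by Theorem \ref{main}.

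3. Let $C_*\to\mathbb Z$ be the free resolution given by a $K(G,1)$ with at most $n$ cells of dimension $k>0$. The module $\partial C_k$ has $n$ generators, and $C_{k-1}/\partial C_k$ embeds in $C_{k-2}$, or in $\mathbb Z$ when $k=1$. By part 2, $\partial C_k$ is free, so $\mathrm{cd}(G)\leq k$. A presentation with $n$ relators extends to a $K(G,1)$ with $n$ cells of dimension two, which gives the last assertion.
\end{proof}

\end{document}
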